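# The torsion burst in the Linial–Meshulam process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add random $d$-simplices one at a time to the complete $(d-1)$-skeleton on $n$ vertices. Experiments show that an enormous torsion group appears in $H_{d-1}$ just before the first large $d$-cycle. We prove this for every $d\ge2$ and find the order of the group: it is $\exp((\kappa_d+o(1))\binom nd)$ with $\kappa_d>0$. We also settle the Łuczak–Peled conjecture that there is no torsion away from the threshold. It is true below the threshold and false above it. Finally, we prove the Linial–Peled conjecture that the threshold is the same for all coefficient rings.

## 1. Introduction

Fix $d\ge2$ and put $N=\binom nd$. A *simplex* is a $(d+1)$-subset of $[n]$, a *ridge* is a $d$-subset, and $\mathcal E$ is the set of ridges. Every complex contains all ridges and is identified with its set of $d$-faces.

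Let $\sigma_1,\sigma_2,\dots$ be a uniformly random ordering of the simplices, and let $Y_m=\{\sigma_1,\dots,\sigma_m\}$. Stopping at an independent binomial time gives the Linial–Meshulam complex $Y(c)=Y_d(n,c/n)$ [LM]. We couple these complexes to increase with $c$.

Write $T(X)$ for the torsion subgroup of $H_{d-1}(X;\mathbb Z)$. A *trivial cycle* is the boundary of a $(d+1)$-dimensional simplex. The *closure* $\operatorname{cl}(X)$ is the set of simplices whose boundary is a real boundary in $X$; it is the union of $X$ and its shadow. The *density* of a set of simplices is its proportion of all simplices.

Let $u_d>0$ be the unique solution of $\mathbb E[\operatorname{Poi}(u)\mid \operatorname{Poi}(u)\ge2]=d+1$, and set
$$\alpha=1-e^{-u_d},\qquad c_d=u_d/\alpha^d .$$

### Previous results

Obayashi and Yoshiwaki [OY] showed that torsion governs how a persistence diagram depends on the coefficient field, and asked how often and how it changes. For this process they found field dependence in all of their 10,000 trials. The state of knowledge was as follows.

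* Aronshtam–Linial [AL] and Linial–Peled [LP] proved that $c_d$ is the threshold for nontrivial real $d$-cycles. Linial and Peled conjectured the same threshold for all coefficient rings. Over finite fields the known lower bound was the collapsibility threshold [ALLM], which is $2.455$ for $d=2$, against $c_2=2.754$. The mod $p$ Betti numbers were also unknown; see [M3].
* Łuczak and Peled [ŁP] conjectured that $T(Y(c))=0$ with high probability (w.h.p.) whenever $|c-c_d|$ is bounded away from $0$. Beyond the collapsible range, integral homology was understood only for $c$ of order at least $\log n$ [ŁP, NP].
* Kahle, Lutz, Newman and Parsons [KLNP] studied the *torsion burst* at $c_d$ experimentally. For $d=2$ their data suggest torsion of order $\exp(\Theta(n^2))$. To my knowledge even the existence of the burst was unproved; see [N, DT].
* Exponentially large torsion is known for determinantal hypertrees [K, M2, MP], as are Cohen–Lenstra statistics at odd primes for $d=2$ [J]. That model weights each complex by $|T|^2$.

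### New results

Let $\mathbb T$ be the unimodular bipartite Galton–Watson tree in which "faces" have degree $d+1$ and "ridges" have degree $\operatorname{Poi}(u_d)$ conditioned to be at least $2$. Let $\mu$ be the expected spectral measure, at a face, of the absolute value of its adjacency operator. Put
$$\kappa_d=\frac{c_d\,\alpha^{d+1}}{d+1}\int\log s\,d\mu(s).$$
Let $\tau$ be the first $m$ for which $H_d(Y_m;\mathbb R)$ is not spanned by trivial cycles.

**Theorem 1 (the torsion burst).** *We have $0<\kappa_d<\infty$, and w.h.p.*
$$\log|T(Y_{\tau-1})|=(\kappa_d+o(1))N,\qquad \max_m\log|T(Y_m)|=(\kappa_d+o(1))N .$$
*Moreover, w.h.p. the density of $\operatorname{cl}(Y_m)$ jumps from $o(1)$ to $\alpha^{d+1}+o(1)$ in a single step $\tau'<\tau$, and $\tau-\tau'$ is bounded in probability.*

**Theorem 2 (away from the threshold).** *Fix $c$.*

(a) *If $c<c_d$, then w.h.p. every $X\subseteq Y(c)$ has $T(X)=0$, and its top homology over every coefficient ring is generated by trivial cycles.*

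(b) *If $c>c_d$, then $|T(Y(c))|$ is even with probability bounded away from $0$ when $d=2$, and w.h.p. when $d\ge3$.*

(c) *If $c>c_d$, then w.h.p. $\log|T(Y_m)|=o(N)$, uniformly over all $Y_m\supseteq Y(c)$.*

**Theorem 3.** *For every fixed field $\mathbb F$, w.h.p.*
$$\max_m\big(\dim H_{d-1}(Y_m;\mathbb F)-\dim H_{d-1}(Y_m;\mathbb R)\big)=o(N).$$

These theorems answer the questions of [OY] for this process. Up to time $(1-\varepsilon)\tau$, its persistence diagram is w.h.p. identical over all fields. By time $\tau-1$ it depends on the field. Its law of large numbers is nevertheless the same over every fixed field. We do not address the Cohen–Lenstra conjectures of [KLNP].

**Method.** The torsion at time $\tau-1$ is essentially a determinant, and the difficulty is to control very small singular values. The main step is Proposition 7: at the threshold, an approximate cocycle that is small on a positive proportion of the relevant simplices is small on almost all of them. This is a form of no-gaps delocalization [RV]. Its proof is a swapping argument in the spirit of [KKS], which exchanges single simplices for large stacked balls.

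Throughout, $C$ denotes a constant that may change from line to line, and $o(\cdot)$ for random quantities is meant in probability.

## 2. Preliminaries

Write $Z(X)=H_d(X;\mathbb R)$ and $\operatorname{null}X=\dim Z(X)$. Let $M_X$ be the matrix with rows $\partial\sigma$, $\sigma\in X$, and let $\mathcal L(X)$ be its row lattice. Then $T(X)$ is the torsion subgroup of $\mathbb Z^{\mathcal E}/\mathcal L(X)$. Its order is the gcd of the nonzero minors of $M_X$ of maximal size.

A *filling* of $\sigma$ in $X$ is a real $d$-chain in $X$ with boundary $\partial\sigma$. Norms are Euclidean, and singular values are listed as $s_1\ge s_2\ge\cdots$.

### 2.1 The real threshold

Put
$$\phi_c(t)=1-e^{-ct^d},\qquad \Phi_c(t)=\frac{ct^{d+1}}{d+1}-\mathbb P(\operatorname{Poi}(ct^d)\ge2),$$
and let $\alpha_c$ be the largest fixed point of $\phi_c$. At a fixed point $t>0$, with $u=ct^d$, we have $ct^{d+1}=\mathbb E[\operatorname{Poi}(u);\operatorname{Poi}(u)\ge2]$. So $\Phi_c(t)$ has the sign of $u-u_d$. In particular,
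$$\phi_{c_d}(t)=t\ \text{ and }\ \Phi_{c_d}(t)=0\quad\Longrightarrow\quad t\in\{0,\alpha\}.\tag{1}$$

Also $\phi_{c_d}'(\alpha)=du_d/(e^{u_d}-1)<1$. Indeed, after substituting $d+1=u(e^u-1)/(e^u-1-u)$, this says $u<2\sinh(u/2)$. It follows that $u/(1-e^{-u})^d$ increases on a neighbourhood of $[u_d,\infty)$. Hence $\alpha_{c_d}=\alpha$, and $\alpha_c$ is continuous on a neighbourhood of $[c_d,\infty)$.

We use the main results of Linial and Peled.

**Theorem LP** [LP]. *For $c<c_d$, w.h.p. $Z(Y(c))$ is spanned by trivial cycles and $\operatorname{cl}(Y(c))$ has density $o(1)$. For $c>c_d$, w.h.p. $\operatorname{null}Y(c)=(\Phi_c(\alpha_c)+o(1))N$ and $\operatorname{cl}(Y(c))$ has density $\alpha_c^{d+1}+o(1)$.*

Thus $\operatorname{null}Y(c)=o(N)$ if $c\le c_d+o(1)$. In particular $c_d\le d+1$.

### 2.2 Local structure

The ridge–face incidence graph of $Y=Y(c)$ converges locally, in probability, to the Poisson tree [ALLM, LP]. In this tree each ridge has $\operatorname{Poi}(c)$ child faces, each with a new vertex and $d$ child ridges. The same exploration shows that the neighbourhoods of any fixed number of specified ridges are asymptotically disjoint and independent.

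Let $\ell=\ell(n)\to\infty$ sufficiently slowly. A ridge $e$ is *frozen* if every real cocycle of $Y$ supported within distance $2\ell$ of $e$ vanishes at $e$. On the tree, $e$ is frozen exactly when some child face has all its child ridges frozen to one smaller depth. So the probability of being frozen is an iterate of $\phi_c$ started at $1$, which tends to $\alpha_c$.

Let $F=F(Y)$ be the set of frozen ridges and $I$ the set of ridges in no face. Let $\mathcal K(F)$ be the set of simplices all of whose ridges are frozen. The following hold w.h.p. when $c$ has a limit in $[c_d,\infty)$.

**(L1)** Consider the average of a product of bounded factors over boundedly many independent uniform vertices. Suppose one factor is $1_F(e)$ or $1_I(e)$, and every other factor omits a vertex of $e$. Replacing that factor by $\alpha_c$ or $e^{-c}$, respectively, changes the average by $o(1)$, uniformly in the other factors.

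Indeed, $d$ applications of Cauchy–Schwarz bound the error in terms of the average product of the centred indicator over the $2^d$ ridges of an octahedron. This average is nonnegative and has expectation $o(1)$.

**(L2)** A real boundary whose ridges are at pairwise distance greater than $2\ell$ is supported on $F$, since cocycles annihilate it. Hence $\operatorname{cl}(Y)\setminus\mathcal K(F)$ has density $o(1)$. For fixed $c>c_d$, so does $\operatorname{cl}(Y)\,\triangle\,\mathcal K(F)$, by (L1) and Theorem LP.

**(L3)** For $c\le c'$, we have $|F(Y(c))\setminus F(Y(c'))|=o(N)$. The reverse difference has size $(\alpha_{c'}-\alpha_c+o(1))N$.

**(L4)** A ridge is *free* if it lies in exactly one face. Delete all faces having a free ridge, and repeat for $\ell$ rounds. These collapses preserve $T$, and they restrict to collapses of any subcomplex. Let $R$ be the set of remaining faces and $E$ the set of their ridges. Then $|E\setminus F|=o(N)$. If $c\to c_d$, the incidence graph of $(R,E)$ converges locally to $\mathbb T$, and $|R|/N$ and $|E|/N$ both tend to $c_d\alpha^{d+1}/(d+1)$.

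Statements (L3) and (L4) are read off from the Poisson tree. There a face survives when each of its ridges is frozen in the branch leading away from that face.

**Lemma 4 (cones).** *Suppose $G$ contains all but a proportion $\eta$ of $\mathcal K(F)$. Then there are a vertex set $W$ with $|W|\le\sqrt n$ and a set $F'\subseteq F$ of ridges disjoint from $W$, with $|F\setminus F'|\le C\eta N$, such that each $e\in F'$ has a cone $e\cup\{w_e\}\in G$ with $w_e\in W$.*

*Proof.* By (L1) and Markov's inequality, all but $C\eta N$ frozen ridges lie in at least $\alpha_c^dn/2$ simplices of $G$. A random $W$ serves all of these that it does not meet. ∎

With suitable signs, the boundary matrix of these cones is the coordinate projection onto $F'$ plus a matrix supported on the $O(n^{d-1/2})$ columns meeting $W$.

### 2.3 Spectra

The squared singular values of $M_X$ sum to $(d+1)|X|$, and the product of the nonzero ones is a positive integer. This gives Lück's bound [Lü]: if $|X|=O(N)$ and $\lambda<1$, then
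$$\#\{i:0<s_i(M_X)\le\lambda\}\le CN/\log(1/\lambda).\tag2$$

We use the following standard facts; see [BLS] and [LP, §§3–4]. If incidence graphs converge locally to a subforest of a Poisson tree, then their spectral measures $\mu_v$ converge jointly with the neighbourhood of the root $v$. On the limit, $\gamma_v=\int\lambda(\lambda^2+s^2)^{-1}d\mu_v(s)$ satisfies
$$\gamma_v^{-1}=\lambda+\sum_{w\sim v}\gamma_{w\to v},\qquad \gamma_{v\to w}^{-1}=\lambda+\sum_{w'\sim v,\ w'\ne w}\gamma_{w'\to v}.\tag3$$
Here $\gamma_{v\to w}$ is computed in the branch at $v$ leading away from $w$.

For $\sigma\in X$ put
$$y_\sigma(X)=\max\{z(\sigma)^2:z\in Z(X),\ \|z\|\le1\}=\mu_\sigma(\{0\}).$$
If $y_\sigma>0$, then $\sigma$ has a filling in $X\setminus\{\sigma\}$ of squared norm at most $1/y_\sigma$. By (2), the average of $\lambda\gamma_\sigma-y_\sigma\ge0$ tends to $0$ with $\lambda$, uniformly in $n$. Thus $y_\sigma$ also converges jointly with the neighbourhood of $\sigma$.

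### 2.4 Small subcomplexes

Call two faces adjacent if they share a ridge. The next lemma is a quantitative form of a result of [ALLM]. A similar count using spanning trees appears in [J].

**Lemma 5.** *There is $\delta>0$ such that w.h.p. every connected $S\subseteq Y_{2N}$ with $|S|\le\delta N$ is a trivial cycle or has at least $\delta|S|$ free ridges. Moreover, the trivial cycles are disjoint, and there are at most $\log n$ of them.*

*Proof.* Let $s=|S|$, and suppose fewer than $s/100$ faces have a free ridge. Then $t\ge0.99s$ vertices of the adjacency graph have degree at least $3$.

Take a maximal family of disjoint $3$-stars, say $r$ of them. It extends to a spanning tree with at least $r$ leaves. Alternatively, join every vertex of degree at least $3$ outside the stars to a neighbour inside them. This forest extends to a spanning tree with at least $t-12r$ leaves. So some spanning tree has at least $t/13$ leaves, and at least $s/20$ of them have no free ridge.

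For each such leaf, designate a neighbour across each of its ridges. Select these leaves independently with probability $1/2$, and retain those with no designated neighbour selected. This produces a set $S''$ of $\lceil\varepsilon s\rceil$ faces, with $\varepsilon=\varepsilon(d)>0$, such that $S\setminus S''$ is connected and covers every ridge of $S$.

There are at most $n^d(Cn)^{s-|S''|}$ choices for $S\setminus S''$. Its ridges span at most $Cs^{1+1/d}$ simplices, by Kruskal–Katona. So there are at most $(Cs^{1/d})^{|S''|}$ choices for $S''$. The expected number of such $S$ is therefore at most $n^dC^s(s^{1/d}/n)^{\varepsilon s}$. This sums to $o(1)$ over $s_0\le s\le\delta N$, for suitable constants $s_0$ and $\delta$.

If $s<s_0$ and $S$ has no free ridge, every vertex of $S$ lies in at least $d+1$ faces. So $S$ has at most $s$ vertices, with equality only for a trivial cycle. W.h.p. no bounded subcomplex has more faces than vertices. Decreasing $\delta$ gives the first claim, which implies disjointness. The expected number of trivial cycles is $O(1)$. ∎

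For $X\subseteq Y_{2N}$, let $k(X)$ be $\operatorname{null}X$ minus the number of trivial cycles in $X$. Call a face *ordinary* if it lies in no trivial cycle of $X$. Removing an ordinary face with $y_\sigma>0$ lowers $k$ by one, and removing any other face leaves $k$ unchanged. Put $\Lambda(k)=\exp(C_0\log^2(2N/k))$ for a large constant $C_0$.

**Lemma 6.** *On the event of Lemma 5, let $X\subseteq Y_{2N}$ and $1\le k\le\min(k(X),N)$. Then at least $\delta N/2$ ordinary faces have $y_\sigma(X)\ge1/\Lambda(k)$.*

*Proof.* Delete one face from each trivial cycle, which can only decrease the $y_\sigma$. Put $S_t=\{\sigma:y_\sigma\ge t^2\}$. Since $\sum y_\sigma\ge k$ and $y_\sigma\le1$, we have $|S_t|\ge k/2$ at $t^2=k/(4N)$.

Suppose $k/2\le|S_t|\le\delta N$. Then $S_t$ has at least $\delta|S_t|$ free ridges, and at least half of them have degree at most $CN/k$ in $X$. At such a ridge, the cycle equation gives a face outside $S_t$ with $\sqrt{y_\sigma}\ge tk/(CN)$. Hence
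$$|S_{tk/(CN)}|\ge\Big(1+\frac{\delta}{2d+2}\Big)|S_t|.$$
After $O(\log(2N/k))$ iterations the size exceeds $\delta N$. ∎

## 3. Proofs of Theorems 2 and 3

### Proof of Theorem 3

We adapt the pinning method of [CEGHR]. Fix $\varepsilon_0\in(0,1/2)$, choose $\varepsilon$ uniformly in $[0,\varepsilon_0]$, and let $P$ contain each ridge independently with probability $\varepsilon$.

For a complex $X$, take the quotient of $\mathbb F^{\mathcal E}$ by $\mathbb F^P$ and the boundaries of $X$. Let $v_e$ and $v_\sigma$ be the images of $e$ and $\partial\sigma$, and put $A(X)=\{e:v_e=0\}$. Call $\sigma$ *exceptional* if at least two of its ridges lie outside $A(X)$ and $v_\sigma\in\mathbb Fv_{i(\sigma)}$ for some ridge $i(\sigma)$. We claim that exceptional simplices have expected density $o(1)$, uniformly in $X$.

Call $e\notin A(X)$ *$(L,j)$-vulnerable* if there are $L$ sets of at most $j$ ridges, each spanning $v_e$, with no ridge in more than two of the sets. Fix $\varepsilon'>0$. For large $L$, raising $\varepsilon$ by $\varepsilon'$ puts a vulnerable ridge into $A(X)$ with probability at least $1/2$. But the expected increase of the monotone quantity $|A(X)|\le N$ is at most $\varepsilon'N/\varepsilon_0$. So, for fixed $j$, the expected proportion of vulnerable ridges tends to $0$ as $L\to\infty$, uniformly in $n$ and $X$.

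It follows that, for fixed $h$, the nonzero $v_e$ inside a random $h$-set of vertices are independent with probability $1-o(1)$. Indeed, suppose $v_e\ne0$ is spanned by the other ridges of a positive proportion of the $h$-sets containing $e$. Then $\Omega(n)$ of those sets are disjoint outside $e$, so $e$ is vulnerable.

Now let $e\notin A(X)$ lie in at least $\eta n$ exceptional simplices.

* Suppose $L$ of their vectors $v_\sigma$ are independent. Their ridges $i(\sigma)$ are then distinct. The sets consisting of $i(\sigma)$ and the other ridges of $\sigma$ show that $e$ is $(L,d+1)$-vulnerable.
* Otherwise, any $L$ of these simplices give a nontrivial relation among nonzero ridge vectors on $d+L$ vertices, since each has a nonzero ridge of its own. By the preceding paragraph, the expected number of such $e$ is $o(N)$.

Letting $L\to\infty$ and then $\eta\to0$ proves the claim.

Consequently only $o(N)$ faces $\sigma$ of $Y=Y(c)$ are exceptional for $Y\setminus\{\sigma\}$. Let $Y'$ consist of the other faces having a ridge outside $A(Y)$. Each $\sigma\in Y'$ has at least two ridges outside $A(Y\setminus\{\sigma\})$. So, in the quotient for $Y\setminus\{\sigma\}$, the vector $v_\sigma$ is not a multiple of any $v_i$. Thus $v_\sigma\ne0$ and $A(Y\setminus\{\sigma\})=A(Y)$. The boundaries of $Y'$ are therefore independent modulo $\mathbb F^{A(Y)}$, and
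$$\operatorname{rank}_{\mathbb F}M_Y+|P|\ \ge\ |A(Y)|+|Y'|\ \ge\ \operatorname{rank}_{\mathbb R}M_Y-o(N).$$
The last inequality holds because all but $o(N)$ rows outside $Y'$ are supported on $A(Y)$.

Letting $\varepsilon_0\to0$ proves the result at each fixed $c$. Uniformity in $m$ follows because ranks change by at most one per step, and because the limit of $\dim H_{d-1}(Y(c);\mathbb R)/N$ tends to $0$ as $c\to\infty$. ∎

### Proof of Theorem 2(a)

Let $\overline{\mathcal L}_m$ be the lattice of integer points in the real span of $\mathcal L(Y_m)$. Its covolume is at least $1$. A step that raises the real rank multiplies the covolume by at most $\sqrt{d+1}$, and other steps leave it unchanged.

Suppose step $m+1$ raises the real rank but $\partial\sigma_{m+1}=l+pw$, with $l\in\mathcal L(Y_m)$, $w$ integral and $p$ prime. Then $w\in\overline{\mathcal L}_{m+1}$, so the factor is at most $\sqrt{d+1}/p$. Hence there are at most $CN/\log K$ such steps with $p>K$.

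Let $\pi_m$ be the probability that $\partial\sigma_{m+1}$ is a mod $p$ boundary in $Y_m$ for some prime $p$. By exchangeability, $\pi_m$ is nondecreasing. Take $c<c''<c'<c_d$. Theorem 3 for the primes $p\le K$, together with Theorem LP, gives
$$\sum_{m\le c'N/(d+1)}\pi_m\le CN/\log K+o(N).$$
As $K$ is arbitrary, $\pi_m=o(1)$ for $m=\lfloor c''N/(d+1)\rfloor$.

By exchangeability again, the union of the supports of all mod $p$ cycles of $Y_{m+1}$, over all $p$, has expected size $(m+1)\pi_m=o(N)$. This union has no free ridge, so by Lemma 5 it is a disjoint union of trivial cycles. Thus every subcomplex has the same Betti numbers over all prime fields, and so has no torsion. The universal coefficient theorem gives the statement for all rings. ∎

### Proof of Theorem 2(b)

The obstruction is the Möbius strip, which is the basic example in [OY]. Mészáros [M1] used its pentagon cocycle for hypertrees.

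Take vertices indexed by $\mathbb Z/5$ and a disjoint set $\omega$ of $d-2$ vertices. Let $\mathsf M$ have faces $[i,i+1,i+2,\omega]$, and put $e_i=[i,i+1,\omega]$. Call a copy $\mathsf M\subseteq Y=Y(c)$ *good* if, in $Y\setminus\mathsf M$, the ridges $e_i$ lie in no face and all other ridges of $\mathsf M$ are frozen. An *apex* is a further vertex $v$ such that $e\cup\{v\}\in\operatorname{cl}(Y\setminus\mathsf M)$ for all these other ridges $e$.

Suppose a good copy has an apex $v$, and let $z_i=\partial(v*e_i)$. The identity $\partial\sigma=\partial(v*\partial\sigma)$ shows that each $z_i+z_{i+1}$ is a rational boundary in $Y$. As $5$ is odd, so is $z_1$. But the indicator of $\{e_1,\dots,e_5\}$ is a mod $2$ cocycle of $Y$ that takes the value $1$ on $z_1$. So the class of $z_1$ has finite even order.

Given $\mathsf M\subseteq Y$, the copy is good with probability tending to a positive constant. Each of $L$ specified extra vertices then has all the required ridges frozen with probability bounded below, asymptotically independently. By (L2) and symmetry, such a vertex is an apex except with probability $o(1)$. So the number $\mathcal N$ of good copies has $\mathbb E\mathcal N\asymp n^{d-2}$, and the expected number without an apex is $o(n^{d-2})$.

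Any $j\ge1$ faces of $\mathsf M$ span at least $j+d-2$ vertices, and vertex-disjoint copies are good asymptotically independently. Hence $\mathbb E\mathcal N^2=O(1)$ for $d=2$, and $\mathbb E\mathcal N^2\sim(\mathbb E\mathcal N)^2$ for $d\ge3$. The second moment method finishes the proof. ∎

### Proof of Theorem 2(c)

Call step $m$ a *hit* if $\sigma_m\in\operatorname{cl}(Y_{m-1})$. A hit divides the covolume of $\mathcal L(Y_{m-1})$ by the order of $\partial\sigma_m$ in homology. Each of the at most $N$ other steps multiplies it by at most $\sqrt{d+1}$. So at most $CN/\log K$ hits have order greater than $K$.

The set $G_m$ of simplices whose boundary has order at most $K$ increases with $m$. Average over the steps between $c'$ and $c$, where $c_d<c'<c$. By Theorem LP, the expected density of $G_m$ at time $c$ is at least $\alpha_{c'}^{d+1}-O_{c'}(1/\log K)-o(1)$. Fix $\eta>0$, take $c'$ close to $c$, and then take $K$ large. With probability as close to $1$ as we wish, $G_m$ then contains all but a proportion $\eta$ of $\mathcal K(F(Y(c)))$.

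Apply this at the points of a grid $c=c^{(0)}<\dots<c^{(J)}$ along which $\alpha_c$ has increments at most $\eta$ and ends above $1-\eta$. Suppose $Y(c^{(i)})\subseteq Y_m\subseteq Y(c^{(i+1)})$, and take cones from Lemma 4 at time $c^{(i)}$. Collapse $Y(c^{(i+1)})$ as in (L4), without using ridges that meet $W$. This restriction changes $R$ and $E$ by only $o(N)$. Let $U$ be the set of cones over $F'\cap E$.

Adding $U$ to $Y_m$ divides the torsion by a subgroup annihilated by $K!$. By Theorem 3, this subgroup has order $e^{o(N)}$. Next,
$$T(Y_m\cup U)=T((Y_m\cap R)\cup U),$$
and the latter complex has rank at most $|E|+o(N)\le|U|+C\eta N$. Extend $U$ to a maximal independent set of its faces. Hadamard's inequality gives
$$|T(Y_m\cup U)|\le\operatorname{covol}\mathcal L(U)\cdot(d+1)^{C\eta N}.$$
Finally, $\operatorname{covol}\mathcal L(U)^2=\det(\mathrm{Id}+B^{\mathsf T}B)=e^{o(N)}$, where $B$ consists of the $O(n^{d-1/2})$ columns meeting $W$.

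For $Y_m\supseteq Y(c^{(J)})$, omit the collapses and take $E=\mathcal E$. Now let $\eta\to0$. ∎

## 4. Approximate cocycles have no gaps

In this section $c=c(n)\to c_d$, $p=c/n$, $Y=Y(c)$ and $\mathcal K=\mathcal K(F(Y))$. Let $\mathbf s$ be a uniform element of $\mathcal K$, with a uniform ordering of its vertices.

**Proposition 7.** *For every $\eta>0$ there is $K$ such that w.h.p. the following holds. Let $x$ be any linear map from $\mathbb R^{\mathcal E}$ to a Euclidean space, and let $t\ge0$. If*
$$\frac1{|Y|}\sum_{\sigma\in Y}|x(\partial\sigma)|^2\le t^2\quad\text{and}\quad \mathbb P_{\mathbf s}(|x(\partial\mathbf s)|\le t)\ge\eta,$$
*then $\mathbb P_{\mathbf s}(|x(\partial\mathbf s)|>Kt)\le\eta$.*

By scaling, and a limit for $t=0$, we may assume $t=1$. We may also assume that $x$ is real-valued. Indeed, pair a vector-valued $x$ with a standard Gaussian vector. By Markov's inequality, with positive probability the mean square is at most $16$, half of the values of norm at most $1$ stay at most $4$, and half of those of norm above $K$ stay above $K/16$. The scalar statement for $\eta/2$ then applies.

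### 4.1 Anticoncentration on stacked balls

A *stacked ball* $\Gamma$ is built from a simplex by repeatedly gluing a simplex with a new vertex onto a boundary ridge. If it has $f$ faces, it has $f+d$ vertices and $f-1$ interior ridges. Let $b$ be its number of boundary ridges.

A *copy* $g$ of $\Gamma$ is given by an injection of its vertices into $[n]$. We orient its faces coherently, so that $\partial g$ is a signed sum of its boundary ridges. A copy *fits* if its interior ridges lie in $I$ and its boundary ridges lie in $F$. By (L1), there are $(1+o(1))\mathcal M$ fitting copies, where
$$\mathcal M=n^{f+d}e^{-c_d(f-1)}\alpha^b.$$

**Lemma 8.** *For all $\eta,\rho>0$ there is $\Gamma$ such that w.h.p. the following holds for all real-valued $x$ and all $K>0$. If $\mathbb P_{\mathbf s}(|x(\partial\mathbf s)|>K)>\eta$, then at most $\rho\mathcal M$ fitting copies satisfy $|x(\partial g)|\le K$.*

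*Proof.* Scale so that $K=1$. Take a stacked ball with $q$ vertex-disjoint boundary ridges, and glue a new simplex, an *ear*, onto each. This is $\Gamma$.

For $\xi\in[-1,1]$, put $\omega(\sigma)=e^{i\xi x(\partial\sigma)}$ on ordered simplices. Let $w(e,v)$ indicate that the $d$ ridges of $e\cup\{v\}$ other than $e$ are frozen, and let $\psi(e)=\mathbb E_v\,w(e,v)\omega(e,v)$.

In the sum of $e^{i\xi x(\partial g)}$ over fitting copies, the exponential factors over boundary ridges. So (L1) removes the interior indicators. Average over the tips of the ears, take absolute values, and use (L1) on the remaining indicators. This gives
$$\frac1{\mathcal M}\Big|\sum_{g\text{ fits}}e^{i\xi x(\partial g)}\Big|\le(\alpha^{-d}\,\mathbb E_e|\psi(e)|)^q+o(1).\tag4$$

Take two independent uniform ordered simplices $\sigma^0,\sigma^{d+1}$. Pass from one to the other through $\sigma^1,\dots,\sigma^d$ by changing one coordinate at a time. Let $\chi$ indicate that all the $\sigma^j$ lie in $\mathcal K$. Applying (L1) to the ridges that use vertices of both ends gives
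$$\mathbb E\,\chi\,|\omega(\sigma^0)-\omega(\sigma^{d+1})|^2=2\alpha^{C}\big(1-|\mathbb E\omega(\mathbf s)|^2\big)+o(1).$$
On the other hand, dropping indicators gives, for each $j$,
$$\mathbb E\,\chi\,|\omega(\sigma^j)-\omega(\sigma^{j+1})|^2\le\mathbb E\,w(e,v)w(e,v')|\omega(e,v)-\omega(e,v')|^2=2(\alpha^{2d}-\mathbb E|\psi|^2)+o(1).$$
The law of $x(\partial\mathbf s)$ is symmetric, so $1-|\mathbb E\omega(\mathbf s)|^2\ge\mathbb E\sin^2(\xi x(\partial\mathbf s))$. By the triangle inequality, (4) is therefore at most
$$\exp\big(-c'q\,\mathbb E\sin^2(\xi x(\partial\mathbf s))\big)+o(1),\qquad c'=c'(d)>0,$$
uniformly in $x$ and $\xi$.

For $|a|\ge1$ we have $\int_{-1}^1e^{-L\sin^2\xi a}\,d\xi\le C/\sqrt L$. By Jensen's inequality, conditioning on $|x(\partial\mathbf s)|>1$, the last bound has integral at most $C/\sqrt{\eta q}+o(1)$. Now use
$$1_{|a|\le1}\le2\int_{-1}^1(1-|\xi|)e^{i\xi a}\,d\xi$$
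and take $q$ large. ∎

### 4.2 Exchanging balls for simplices

Fix $\Gamma$. A *block* is a copy $g\subseteq Y$ whose interior ridges lie in no other face of $Y$. There are $(1+o(1))\alpha^{-b}p^f\mathcal M=\Theta(N)$ blocks.

Mark every copy independently with a small fixed probability $\beta$. Independently, let $\Sigma_0$ be a binomial random set of simplices of expected size
$$h=\tfrac12\beta p^f\mathcal M=\Theta(\beta N).$$
Put $Y^+=Y\cup\Sigma_0$. Let $Y^*$ be obtained from $Y$ by deleting all faces of marked blocks and then adding $\Sigma_0$.

**Lemma 9.** *For all sufficiently small $\beta$, w.h.p. $\operatorname{null}Y^*=o(N)$.*

*Proof.* The local limit of $Y^*$ is obtained by the same operation on a Poisson tree. By §2.3, $\operatorname{null}Y^*/N$ converges to a constant $\nu_\beta$, which is the total mass of $y$ per ridge in the limit. Clearly $\nu_\beta=O(\beta)$. Suppose that $\nu_\beta>0$ along a sequence $\beta\to0$.

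On the limit put
$$r_{e\to\sigma}=\lim_{\lambda\downarrow0}\gamma_{e\to\sigma}/\lambda\in(0,\infty],\qquad w_{\sigma\to e}=\Big(1+\sum_{e'\subset\sigma,\,e'\ne e}r_{e'\to\sigma}\Big)^{-1}.$$
By (3),
$$r_{e\to\sigma}^{-1}=\sum_{\sigma'\supset e,\ \sigma'\ne\sigma}w_{\sigma'\to e},\qquad y_\sigma^{-1}=1+\sum_{e\subset\sigma}r_{e\to\sigma}.$$
Let $S=\{\sigma:y_\sigma>0\}$. Let each $\sigma\in S$ send to each of its ridges the mass
$$r_{e\to\sigma}y_\sigma=w_{\sigma\to e}\Big/\sum_{\sigma'\supset e}w_{\sigma'\to e}.$$
It sends $1-y_\sigma$ in total, and each ridge of $S$ receives $1$. By mass transport, $\nu_\beta$ is the number of faces of $S$ minus the number of its ridges, both counted per ridge of the complex. A face lies in $S$ when all incoming $r$ are finite. A ridge belongs to $S$ when at least two incoming $w$ are positive.

Let $t_\beta$ be the probability that $r_{e\to\sigma}<\infty$ when the deletions are performed within the branch at $e$ alone. These events are independent for disjoint branches. Except with probability $O(\beta)$, no marked copy or face of $\Sigma_0$ lies near the root, and then these messages agree with the true ones. Therefore, as $\beta\to0$,
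$$t_\beta=\phi_{c_d}(t_\beta)+o_\beta(1),\qquad \nu_\beta=\Phi_{c_d}(t_\beta)+o_\beta(1).$$
By Lemma 6, $S$ has at least $\delta/2$ faces per ridge of the complex, so $t_\beta$ is bounded below. Now (1) forces $t_\beta\to\alpha$.

If a block is present in $Y^*$ and its $b$ incoming boundary messages are finite, then its faces lie in $S$. Let $\mathcal A_g$ be the event that

* $g$ is a block sharing no face with $\Sigma_0$ or with another marked block, and
* $\operatorname{null}(Y^*\cup g)>\operatorname{null}(Y^*\setminus g)$.

We have shown that $\sum_g\mathbb P(\mathcal A_g)\ge(1-o_\beta(1))p^f\mathcal M$ for large $n$. The event $\mathcal A_g$ does not depend on the mark of $g$. So the expected number of marked $g$ satisfying it is at least $(2-o_\beta(1))h$.

Each such $g$ gives a cycle of $Y^+$ that is nonzero on $g$ and zero on the other such blocks. These cycles are independent. But $\mathbb E\operatorname{null}Y^+\le h+o(N)$, a contradiction. ∎

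### 4.3 Proof of Proposition 7

Put $\theta=\eta\alpha^{d+1}/4$, and let $a$ be the even integer nearest to $\theta h$. We choose constants in this order: $\rho$ small, $\Gamma$ from Lemma 8, $\beta$ small, $K_1$ large, $\lambda$ small, $K_2$ large. Set $K=K_1+2bK_2$.

Suppose $x$ is a real-valued counterexample with $t=1$, chosen as a function of $Y$. We show that w.h.p. it produces a certain configuration. We then show that such configurations are exponentially unlikely.

**Step 1: redundant blocks.** Since $\Sigma_0$ is independent of $Y$, w.h.p. there is $\Sigma\subseteq(\Sigma_0\cap\mathcal K)\setminus Y$ of size $3a$ on which $|x(\partial\sigma)|\le1$.

For each fixed $\varepsilon>0$, the closure of $Y(c_d+\varepsilon)$ contains all but $o(N)$ simplices of $\Sigma_0\cap\mathcal K$, by (L2), (L3) and independence. So adding $\Sigma$ to $Y$ raises the rank by only $o(N)$, and
$$\operatorname{null}(Y\cup\Sigma)\ge3a-o(N).$$

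Call a marked block *clean* if it shares no ridge with another marked block or with $\Sigma_0$, and $|x(\partial g)|\le K_1$. Only $O(\beta^2N)$ marked blocks fail the first condition. Among the rest, at most $f|Y|/K_1^2$ fail the second. So the unclean marked blocks have at most $a$ faces in total. By Lemma 9, deleting the clean blocks from $Y\cup\Sigma$ leaves nullity at most $a+o(N)$.

A cycle of $Y\cup\Sigma$ is constant on each clean block, so each such block acts as a single cell with boundary $\partial g$. Choose a basis from these boundaries, modulo the boundaries of the other faces. At least $2a-o(N)$ clean blocks are left over. Let $J$ consist of $a$ of them, let $Y'$ be $Y$ with their faces removed, and put $X=Y'\cup\Sigma$. Then $\partial g$ is a real boundary in $X$ for every $g\in J$.

**Step 2: the blocks lie in a thin slab.** The following objects depend only on $(Y',\Sigma)$.

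* $\mathcal P$ is the set of copies whose interior ridges lie in no face of $Y'$ and whose boundary is a real boundary in $X$. It contains $J$.
* $V$ is the span of the right singular vectors of $M_X$ with singular values in $(0,\lambda]$. By (2), $\dim V\le D:=\lceil CN/\log(1/\lambda)\rceil$.
* A *slab* is a set $\{g\in\mathcal P:|v(\partial g)|\le K_1+bK_2\}$ with $v\in V$. It is *thin* if it has at most $2\rho\mathcal M$ elements.

Apply (L2) to $Y^+\supseteq X$. A member of $\mathcal P$ that does not fit must contain a ridge of $J$, or a ridge of $F(Y^+)\setminus F(Y)$, or two ridges within distance $2\ell$ in $Y^+$. By (L3), for small $\beta$ there are at most $\rho\mathcal M/2$ such copies. In particular, $|\mathcal P|\le2\mathcal M$.

Write $x=x_0+x_1+x_2$ orthogonally, with $x_0\in\ker M_X$, $x_1\in V$, and $x_2$ in the span of the remaining singular vectors. Then $x_0(\partial g)=0$ for $g\in\mathcal P$, and
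$$\|x_2\|^2\le\lambda^{-2}\|M_Xx\|^2\le3N/\lambda^2.$$
For large $K_2$, the ridges with $|x_2(e)|>K_2$ number at most $a/2$ and lie in at most $\rho\mathcal M/2$ copies.

The slab of $x_1$ therefore contains at least half of $J$. Apart from at most $\rho\mathcal M$ exceptions, its members fit and satisfy $|x(\partial g)|\le K$. By Lemma 8 it is thin.

**Step 3: counting.** Fix any $(Y',\Sigma)$ with $|Y'|\le2N$, $|\Sigma|=3a$ and $|\mathcal P|\le2\mathcal M$. Pad $\mathcal P$ to size $\lceil2\mathcal M\rceil$ with elements that lie in no slab. We use the Vapnik–Chervonenkis symmetrization.

Draw $L=\lceil a/\rho\rceil$ independent uniform elements. Given that the first $a/2$ lie in a thin slab, Markov's inequality shows that, with probability at least $1/2$, that slab contains at most $3a$ sample points.

The traces of slabs on the sample are determined by an arrangement of $2L$ hyperplanes in $V$, so there are at most $(4eL/D)^D$ traces. After a random permutation of the sample, a given trace of size at most $3a$ contains the first $a/2$ points with probability at most $(3\rho)^{a/2}$. Thus the first $a/2$ points lie in some thin slab with probability at most
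$$2(4eL/D)^D(3\rho)^{a/2}\le(4\rho)^{a/2},$$
provided $\lambda$ is small enough. So at most $(9\sqrt\rho\,\mathcal M)^a/a!$ sets $J\subseteq\mathcal P$ of size $a$ have half their members in a thin slab.

We now bound the expected number of triples $(Y',\Sigma,J)$ with this property for which $Y$ is the disjoint union of $Y'$ and the members of $J$, all members of $J$ are marked, and $\Sigma\subseteq\Sigma_0$. It is at most
$$\sum_{Y'}\mathbb P(Y=Y')\,\frac{h^{3a}}{(3a)!}\,\frac{(9\sqrt\rho\,\mathcal M)^a}{a!}\Big(\frac{\beta p^f}{(1-p)^f}\Big)^a\le\big(C\sqrt\rho\,\theta^{-4}\big)^a,$$
because $\beta p^f\mathcal M=2h$. Here $C$ is an absolute constant, so the bound tends to $0$ if $\rho$ was chosen small enough.

By Steps 1 and 2, a counterexample produces such a triple except on an event of probability $o(1)$. Hence w.h.p. there is no counterexample. ∎

## 5. The jump of the shadow, and short fillings

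Choose $c^\pm=c_d\pm\varepsilon_n$ with $\varepsilon_n\to0$ slowly. Use the notation of §4 for $Y=Y(c^-)$. By Theorem LP, (L2) and (L3), w.h.p. $k(Y)=0$ and $k(Y(c^+))\ge2$, and both $\operatorname{cl}(Y)$ and $\operatorname{cl}(Y(c^+))\,\triangle\,\mathcal K$ have density $o(1)$.

By diagonalization, Proposition 7 holds with $K=n$ and some $\eta=o(1)$. Taking $t$ to be an $\eta$-quantile gives the following, uniformly over the real cocycles $x$ of $Y$:
$$\text{for some }t\ge0,\qquad \mathbb P_{\mathbf s}\big(t\le|x(\partial\mathbf s)|\le nt\big)=1-o(1).\tag5$$

A generic cocycle of $Y_m$ annihilates $\partial\sigma$ exactly when $\sigma\in\operatorname{cl}(Y_m)$. So, for $Y\subseteq Y_m\subseteq Y(c^+)$, the closure contains either almost none or almost all of $\mathcal K$.

Let $\tau'$ be the first time its density exceeds $\eta_n$, for a deterministic $\eta_n\to0$ that decreases slowly enough. Then w.h.p. $Y\subseteq Y_{\tau'-1}$, and $\operatorname{cl}(Y_{\tau'})\,\triangle\,\mathcal K$ has density $o(1)$. This is the jump in Theorem 1.

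**Lemma 10.** *W.h.p. $\tau'<\tau$, and $\tau-\tau'$ is bounded in probability.*

*Proof.* Let $\tau_2$ be the first time that $k=2$. Run the process backwards from $Y_{2N}$, deleting uniformly random faces. By Lemma 6, each deletion lowers a positive $k$ with probability at least $\delta/4$. Hence
$$\mathbb P(\tau_2>\tau+L)\le(1-\delta/4)^L+o(1).$$

The steps $\tau$ and $\tau_2$ are hits, and $\tau'$ is not. Up to time $\tau'$, each step is a hit with conditional probability at most $\eta_n$. So the probability that $\tau_2\le\min(\tau+L,\tau')$ is at most $L\eta_n$.

The same bound on hits holds conditionally on the entire sequence of non-hit faces. This is because each non-hit face is uniform outside the current closure, whatever hits have occurred. That sequence determines which non-hit is step $\tau'$. If $\tau<\tau'\le\tau+L$, then one of the $L$ preceding non-hits is immediately followed by a hit. This also has probability at most $L\eta_n$.

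Letting $L\to\infty$ slowly gives $\mathbb P(\tau<\tau')\to0$. After $\tau'$, each step is a hit that completes no trivial cycle with probability at least $\alpha^{d+1}-o(1)$. This proves the second claim. ∎

**Lemma 11.** *W.h.p. all but a proportion $o(1)$ of $\mathcal K$ have a filling in $Y_{\tau-1}$ of squared norm at most $n^2\Lambda(1)$.*

*Proof.* Put $\Pi=\operatorname{cl}(Y_{\tau'})\setminus\operatorname{cl}(Y_{\tau'-1})$. Given $Y_{\tau'-1}$ and $\Pi$, the face $\sigma_{\tau'}$ is uniform in $\Pi$. Given $\tau$ and the earlier faces, $\sigma_\tau$ is uniform among the simplices of $\operatorname{cl}(Y_{\tau-1})\setminus Y_{\tau-1}$ that complete no trivial cycle. W.h.p. both sets agree with $\mathcal K$ up to density $o(1)$. So it suffices to show that $y_{\sigma_\tau}(Y_\tau)\ge n^{-2}/\Lambda(1)$ w.h.p.

Choose a generic cocycle $x$ of $Y_{\tau'-1}$. By (5), w.h.p. $\sigma_\tau\in\Pi$, and $|x(\partial\sigma_\tau)|$ and $|x(\partial\sigma_{\tau'})|$ are within a factor $n$ of each other. There is then a cycle $z$ in $Y_{\tau'}\cup\{\sigma_\tau\}$ with $z(\sigma_\tau)\ne0$, and
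$$z(\sigma_\tau)x(\partial\sigma_\tau)+z(\sigma_{\tau'})x(\partial\sigma_{\tau'})=0.$$
Hence $|z(\sigma_\tau)|$ and $|z(\sigma_{\tau'})|$ are also within a factor $n$.

Let $S$ be the set of ordinary faces of $Y_\tau$ with $y_\sigma>0$. Since $k(Y_\tau)=1$, the values $y_\sigma$ on ordinary faces are proportional to $z(\sigma)^2$. Given the set $Y_\tau$, its order is uniform subject to ending in $S$. So the last two members of $S$ form a uniform ordered pair. W.h.p. they come after all the $O(\log n)$ faces that are not ordinary, and then they are $\sigma_{\tau'}$ and $\sigma_\tau$.

Thus two random members of $S$ w.h.p. have $y$-values within a factor $n^2$. By Lemma 6, a proportion at least $\delta/4$ of $S$ has $y_\sigma\ge1/\Lambda(1)$. Therefore a random member w.h.p. has $y_\sigma\ge n^{-2}/\Lambda(1)$. ∎

**Lemma 12.** *There is $\delta'>0$ such that w.h.p. the following holds for all $m\le3N/2$ and $\sqrt N\le k\le\min(k(Y_m),N/2)$. The simplices with a filling in $Y_{m+k}$ of squared norm at most $\Lambda(k)$ have density at least $\delta'$.*

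*Proof.* Fix $m$ and $k$. For $m<i\le m+k$, let $\chi_i$ indicate that $\sigma_i$ has such a filling in $Y_{i-1}$.

Given $Y_i$ and the later faces, the mean of $\chi_i$ is at least $\delta/4$ whenever Lemma 6 applies. Given the earlier faces, its mean is at most twice the density in question. Apply Azuma's inequality in each time direction. Except with probability $e^{-\Omega(k)}$, both sums of conditional means are within $\delta k/16$ of $\sum\chi_i$. A union bound over $m$ and $k$ finishes the proof. ∎

Let $X$ be $Y_{\tau-1}$ with one face removed from each trivial cycle. Then $T(X)=T(Y_{\tau-1})$ and the rows of $M_X$ are independent, so fillings in $X$ are unique.

**Lemma 13.** *For every $\eta>0$, w.h.p. there is $G\subseteq\mathcal K\cap\operatorname{cl}(X)$, containing all but a proportion $\eta$ of $\mathcal K$, with the following property. If the rows of $Q$ are the fillings in $X$ of at most $N$ members of $G$, then for each fixed $\varepsilon\in(0,1/2)$,*
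$$\sum_{i\le\varepsilon N}\log^+s_i(Q)\le\big(C_\eta\,\varepsilon\log^2(1/\varepsilon)+o(1)\big)N.$$

*Proof.* Fix a small $\varepsilon_0>0$, and consider the scales $k_j=\lfloor2^{-j}\varepsilon_0N\rfloor\ge\sqrt N$, $j\ge1$. Let $X_j$ be the complex $k_j$ steps after $k(Y_m)$ first reaches $k_j$. Then $X_j\supseteq Y_\tau$ and $\operatorname{null}X_j\le3k_j$. By Theorem LP, (L2) and (L3), the set $\operatorname{cl}(X_j)\setminus\mathcal K$ has density at most $\delta'/2$ if $\varepsilon_0$ is small.

Let $x_j:\mathbb R^{\mathcal E}\to\mathbb R^{X_j}$ be the pseudoinverse of the boundary map. It sends $\partial\sigma$ to the shortest filling of $\sigma$ when a filling exists. In particular $|x_j(\partial\sigma)|\le1$ on $Y$.

For a linear map $x$, let $\|x\|_*$ be the larger of the root mean square of $|x(\partial\sigma)|$ on $Y$ and its least median on $\mathcal K$. Lemma 12 and Proposition 7 give $\|x_j\|_*\le C\Lambda(k_j)^{1/2}\le e^{Cj^2}$. Proposition 7 with $\eta=1/4$ gives
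$$\|x\oplus x'\|_*\le K_0(\|x\|_*+\|x'\|_*).$$
Iterating this inequality, the map $\bigoplus_j(2K_0)^{-j}e^{-Cj^2}x_j$ has $\|\cdot\|_*\le1$.

Apply Proposition 7 to this one map. All but a proportion $\eta/2$ of $\mathcal K$ then satisfy
$$|x_j(\partial\sigma)|\le C_\eta e^{Cj^2}\quad\text{for all }j\text{ simultaneously}.$$
Let $G$ consist of those that also satisfy the conclusion of Lemma 11.

Two fillings in $X_j$ differ by a cycle. So $Q$ is the sum of a matrix of rank at most $3k_j$ and a matrix whose rows have norm at most $C_\eta e^{Cj^2}$. Hence
$$s_{4k_j}(Q)\le C_\eta e^{Cj^2}\sqrt{N/k_j}.$$
This gives $\log^+s_i(Q)\le C_\eta\log^2(2N/i)$ for $i\ge10\sqrt N$.

For smaller $i$, Lemma 11 gives $\log^+s_i(Q)\le C\log^2N$. Here we use that the trivial cycles are disjoint, so passing from $Y_{\tau-1}$ to $X$ changes the norm of a filling by a bounded factor. Summing over $i$ proves the lemma. ∎

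## 6. Proof of Theorem 1

The statements about $\tau'$ were proved in §5. Collapse $Y(c^+)$ as in (L4), leaving faces $R^+$ and ridges $E$. Put $R=R^+\cap X$, and let $A$ be the $R\times E$ submatrix of $M_X$.

Since $|R^+\setminus R|=o(N)$, the singular value distribution of $A$ converges to $\mu$. The rows of $A$ are independent, so $\prod s_i(A)\ge1$. Also $\sum s_i(A)^2=O(N)$. By Fatou's lemma, $\int|\log s|\,d\mu<\infty$. In particular $\mu$ has no atom at $0$.

### Upper bound

By Theorem 2(a) and (c), if $\varepsilon_n\to0$ slowly enough, then $\log|T(Y_m)|=o(N)$ outside the window $Y(c^-)\subseteq Y_m\subseteq Y(c^+)$.

Inside the window, $T(Y_m)=T(Y_m\cap R^+)$, and this complex has rank $|R^+|-o(N)$. So $|T(Y_m)|$ is at most the absolute value of a minor of $M_{R^+}$ of that size. For every fixed $\lambda\in(0,1)$, it follows that
$$\log|T(Y_m)|\le\sum_{i\le|R^+|}\log\max(s_i(M_{R^+}),\lambda)+o(N).$$
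Letting $n\to\infty$ and then $\lambda\to0$ gives the bound $(\kappa_d+o(1))N$.

### Lower bound

Fix $\eta>0$. Apply Lemma 4 to the set $G$ of Lemma 13, and replace $F'$ by $F'\cap E$. Then $|E\setminus F'|\le C\eta N$. Let $U$ be the boundary matrix of the cones and $Q$ their matrix of fillings, so that $U=QM_X$.

Let $Q'$ be any nonsingular square submatrix of $Q$. In $M_X$, replace the rows indexed by the columns of $Q'$ with the corresponding rows of $U$. The result generates an integer lattice with the same real span as $\mathcal L(X)$, and with covolume $|\det Q'|\operatorname{covol}\mathcal L(X)$. The lattice of all integer points in that span has covolume $\operatorname{covol}\mathcal L(X)/|T(X)|$. Therefore
$$|T(X)|\ge1/|\det Q'|.\tag6$$

Split the columns of $Q$ as $(Q_R\mid Q_P)$, where $P=X\setminus R$ is the set of collapsed faces. Consider the columns of $M_X$ at the free ridges used to collapse $P$. On these columns $M_X$ vanishes in the rows $R$, and it is triangular and invertible in the rows $P$. On the same columns $U$ has rank $o(N)$. Hence $Q_P$ has rank $o(N)$.

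Restricting $U=QM_X$ to the columns $E$ now shows that $Q_RA$ differs from the coordinate projection $\pi_{F'}$ by a matrix of rank $r=o(N)$. Let $A^\dagger$ be the pseudoinverse of $A$. Since $AA^\dagger=\mathrm{Id}$,
$$\operatorname{rank}(Q_R-\pi_{F'}A^\dagger)\le r.$$
Thus $\operatorname{rank}Q_R\ge|R|-C\eta N$, and $s_i(Q_R)\le s_{i-r}(A^\dagger)$ for $i>r$.

Take $Q'$ to be a maximal nonsingular submatrix of $Q_R$. Then $|\det Q'|$ is at most the product of the nonzero singular values of $Q_R$. Bound the first $\varepsilon N$ of these by Lemma 13, and the rest by those of $A^\dagger$. By (6),
$$\log|T(X)|\ge{\sum}'\log s_i(A)-C_\eta\,\varepsilon\log^2(1/\varepsilon)N-o(N).$$
Here $\sum'$ omits the $\varepsilon N-o(N)$ smallest singular values of $A$ and at most $C\eta N$ of the largest. Since $\sum s_i(A)^2=O(N)$, the omitted large values contribute at most $C\eta\log(1/\eta)N$.

Let $n\to\infty$, then $\varepsilon\to0$, then $\eta\to0$. We obtain $\log|T(X)|\ge(\kappa_d-o(1))N$.

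### Positivity of $\kappa_d$

We use the Bethe formula, familiar from the monomer–dimer model [Le]. Consider (3) on $\mathbb T$. Faces and ridges both have mean degree $d+1$. They also have the same expected spectral measure $\mu$, because $|R|=|E|+o(N)$. We claim that
$$\int\log(\lambda^2+s^2)\,d\mu=-\mathbb E\log\gamma_\sigma-\mathbb E\log\gamma_e-(d+1)\,\mathbb E\log(1+\gamma_{\sigma\to e}\gamma_{e\to\sigma}),\tag7$$
where the expectations are at a root face, a root ridge and a root edge.

Both sides are $2\log\lambda+o(1)$ as $\lambda\to\infty$, and both have derivative $\mathbb E\gamma_\sigma+\mathbb E\gamma_e$. On the right, the derivatives of the messages are bounded by $\lambda^{-2}$, and they cancel because $\gamma_v=\gamma_{v\to w}/(1+\gamma_{v\to w}\gamma_{w\to v})$. This proves (7).

Put $\pi_{\sigma e}=\gamma_\sigma\gamma_{e\to\sigma}=\gamma_e\gamma_{\sigma\to e}$. Then
$$1-\pi_{\sigma e}=\frac1{1+\gamma_{\sigma\to e}\gamma_{e\to\sigma}},\qquad \pi_{\sigma e}(1-\pi_{\sigma e})=\gamma_\sigma\gamma_e,\qquad\sum_{w\sim v}\pi_{vw}=1-\lambda\gamma_v.$$
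With $H(t)=(1-t)\log(1-t)-t\log t$, the right side of (7) becomes
$$\mathbb E\sum_{e\subset\sigma}H(\pi_{\sigma e})-\mathbb E[\lambda\gamma_\sigma\log\gamma_\sigma]-\mathbb E[\lambda\gamma_e\log\gamma_e].$$
We have $\gamma_v\le1/\lambda$. Also $\log(1/\lambda)\,\mathbb E[\lambda\gamma_v]\to0$ as $\lambda\to0$, since $\log s$ is $\mu$-integrable. Hence
$$2\int\log s\,d\mu\ge\limsup_{\lambda\to0}\mathbb E\sum_{i=0}^dH\Big(\frac{\xi_i}{\xi_0+\dots+\xi_d}\Big),\tag8$$
where the $\xi_i$ are independent copies of $\xi=\gamma_{e\to\sigma}$.

The function $H$ is strictly concave on $[0,1/2]$, vanishes at $0$ and $1/2$, and satisfies $H(1-t)=-H(t)$. So its sum over a probability vector is nonnegative, and is positive if at least three entries are positive. When one entry exceeds $1/2$, this follows from strict subadditivity applied to the others. Since $d+1\ge3$, it remains to show that the $\xi_i$ are within a bounded factor of each other with probability bounded below.

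By (3), $\xi\le\lambda+\min_j\sum_{i=1}^d\xi_{ij}$. Here the $\xi_{ij}$ are independent copies of $\xi$, and the number of indices $j$ is $\operatorname{Poi}(u_d)$ conditioned to be positive. Therefore
$$\mathbb P(\xi\le\lambda+dt)\ge\alpha^{-1}\phi_{c_d}\big(\alpha\,\mathbb P(\xi\le t)\big).$$
Since $\phi'_{c_d}(\alpha)<1$, we can fix $w\in(0,1)$ with $w':=\phi_{c_d}(\alpha w)/\alpha>w$. Let $t$ be a $w$-quantile of $\xi$.

For small $\lambda$ we have $t\ge\lambda$. Otherwise $\lambda\gamma_\sigma\ge1/(d+2)$ with probability at least $w^{d+1}$, whereas $\mathbb E[\lambda\gamma_\sigma]\to0$. Hence
$$\mathbb P\big(t\le\xi\le(d+1)t\big)\ge w'-w.$$
So the right side of (8) is positive, and $\kappa_d>0$. ∎

## References

[AL] L. Aronshtam, N. Linial, When does the top homology of a random simplicial complex vanish? *Random Structures Algorithms* 46 (2015).

[ALLM] L. Aronshtam, N. Linial, T. Łuczak, R. Meshulam, Collapsibility and vanishing of top homology in random simplicial complexes, *Discrete Comput. Geom.* 49 (2013).

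[BLS] C. Bordenave, M. Lelarge, J. Salez, The rank of diluted random graphs, *Ann. Probab.* 39 (2011).

[CEGHR] A. Coja-Oghlan, A. Ergür, P. Gao, S. Hetterich, M. Rolvien, The rank of sparse random matrices, *Random Structures Algorithms* 62 (2023).

[DT] T. Dey, R. Tinarrage, Computing integral persistence efficiently, arXiv:2611.35324.

[J] J. Jung, Cohen–Lenstra statistics for determinantal 2-hypertrees, arXiv:2612.16909.

[K] G. Kalai, Enumeration of $\mathbb Q$-acyclic simplicial complexes, *Israel J. Math.* 45 (1983).

[KKS] J. Kahn, J. Komlós, E. Szemerédi, On the probability that a random $\pm1$-matrix is singular, *J. Amer. Math. Soc.* 8 (1995).

[KLNP] M. Kahle, F. Lutz, A. Newman, K. Parsons, Cohen–Lenstra heuristics for torsion in homology of random complexes, *Exp. Math.* 29 (2020).

[Le] M. Lelarge, Counting matchings in irregular bipartite graphs and random lifts, *SODA* 2017.

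[LM] N. Linial, R. Meshulam, Homological connectivity of random 2-complexes, *Combinatorica* 26 (2006).

[LP] N. Linial, Y. Peled, On the phase transition in random simplicial complexes, *Ann. of Math.* 184 (2016).

[Lü] W. Lück, Approximating $L^2$-invariants by their finite-dimensional analogues, *Geom. Funct. Anal.* 4 (1994).

[ŁP] T. Łuczak, Y. Peled, Integral homology of random simplicial complexes, *Discrete Comput. Geom.* 59 (2018).

[M1] A. Mészáros, The 2-torsion of determinantal hypertrees is not Cohen–Lenstra, arXiv:2404.02308.

[M2] A. Mészáros, The homology torsion growth of determinantal hypertrees, arXiv:2506.14694.

[M3] A. Mészáros, Using dense graph limit theory to count cocycles of random simplicial complexes, arXiv:2509.06559.

[MP] A. Mészáros, Y. Peled, Product approximations for uniform spanning trees and determinantal processes, arXiv:2610.11554.

[N] A. Newman, One-sided sharp thresholds for homology of random flag complexes, arXiv:2108.04299.

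[NP] A. Newman, E. Paquette, The integer homology threshold in $Y_d(n,p)$, *Proc. Amer. Math. Soc.* 151 (2023).

[OY] I. Obayashi, M. Yoshiwaki, Field choice problem in persistent homology, arXiv:1911.11350.

[RV] M. Rudelson, R. Vershynin, No-gaps delocalization for general random matrices, *Geom. Funct. Anal.* 26 (2016).
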